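\documentclass[a4paper,10pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\ii}{\sqrt{-1}\,}

\title[DIFFERENTIAL EQUATIONS ON PROJECTIVE HYPERSURFACES]{THE SHARP DEGREE FOR DIFFERENTIAL EQUATIONS OF LINEAR ORDER ON COMPLEX PROJECTIVE HYPERSURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d(n,k)$ be the least degree from which on every smooth hypersurface of $\PP^{n+1}$ carries invariant jet differentials of order $k$ vanishing on an ample divisor. We prove that $d(n,k)$ is asymptotic to $n\log n/(\log\frac kn-1+\frac nk)$ whenever $k-n=n^{1+o(1)}$, and we find its order of magnitude for all larger $k$. The lower bound is a vanishing theorem, in all weighted degrees, for very general hypersurfaces. The upper bound is effective for all $k\ge n\ge 2$.
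\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^{n+1}$, $n\ge2$, be a smooth complex hypersurface of degree $d$, and let $A\to X$ be an ample line bundle. A classical approach to the hyperbolicity of $X$ goes through the bundle $E^{GG}_{k,m}T^*_X$ of jet differentials of order $k$ and weighted degree $m$ \cite{GG80} and its subbundle $E_{k,m}T^*_X$ of invariant ones \cite{Dem97}. Indeed, a section of either bundle twisted by $A^{-1}$ is an algebraic differential equation satisfied by all entire curves in $X$. Sharp hyperbolicity results for almost every hypersurface have recently been obtained by other means \cite{GHX26}, but jet differentials have the advantage of applying to each individual $X$.

Denote by $d(n,k)$ the least integer such that every smooth $X$ of degree $d\ge d(n,k)$ satisfies $H^0(X,E_{k,m}T^*_X\otimes A^{-1})\neq0$ for $m$ large. Diverio \cite{Div08} proved that there are no jet differentials when $k<n$, and gave a table of upper bounds for $d(n,k)$ when $n\le k\le5$. He then showed that $d(n,n)$ is always finite \cite{Div09}. This was made effective in \cite{DMR10}, and the works of B\'erczi and Kirwan \cite{BK24} and of Cadorel \cite{Cad24} give $d(n,n)=O(n^4)$. We know of no better published bound when $k$ is a constant multiple of $n$. At the other end of the table, Merker \cite{Mer15} and Demailly \cite{Dem11} reach the optimal degree $n+3$ when $k$ is very large. On the side of non-existence for $k\ge n$, see \cite{HHMX26} for results on surfaces in small weighted degree.

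In this paper we find the actual size of $d(n,k)$, with the exact constant, when $k-n$ is comparable to $n$. The answer involves the function
$$
\phi(\kappa)=\log\kappa-1+\frac1\kappa=\max_{s>0}\Bigl(\log\bigl(1+\frac\kappa s\bigr)-\frac1s\Bigr),\qquad\kappa>1.
$$
Our first result is a vanishing theorem in order greater than the dimension.

\begin{thm}\label{van}
Let $\epsilon>0$, and let $k=k(n)$ satisfy $k-n=n^{1+o(1)}$ as $n\to\infty$. If $n$ is large enough and
$$
n+3\le d\le(1-\epsilon)\,\frac{n\log n}{\phi(k/n)},
$$
then a very general hypersurface $X\subset\PP^{n+1}$ of degree $d$ satisfies
$$
H^0(X,E^{GG}_{k,m}T^*_X\otimes A^{-1})=0
$$
for all $m\ge1$ and every ample line bundle $A$.
\end{thm}

The graded bundle of $E^{GG}_{k,m}T^*_X$ cannot detect this, since for suitable $m$ it has powers of $K_X$ among its summands. We apply instead the maximum principle on a compact set of jets with mutually orthogonal derivatives, for a random hypersurface. The Levi form of this set is governed by the small eigenvalues of a Gaussian matrix. Their presence is so likely that it can be ensured at all points simultaneously, an idea borrowed from Subag's work on spin glasses \cite{Sub21}.

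The matching existence theorem is effective in every dimension. For $k\ge n$ put
$$
H_k=\sum_{j=1}^k\frac1j,\qquad
\Lambda(n,k)=\sum_{\substack{I\subset\{1,\dots,k\}\\|I|=n}}\ \frac1{\sum_{i\in I}i}\prod_{\substack{i\in I\\ j\in\{1,\dots,k\}\setminus I}}\frac j{j-i}.
$$

\begin{thm}\label{ex}
Let $k\ge n\ge2$. Then $\Lambda(n,k)>\phi\bigl(\frac{k+1}n\bigr)$. If $X\subset\PP^{n+1}$ is a smooth hypersurface of degree
$$
d>\frac{(n+2)H_k}{\Lambda(n,k)}
$$
and $A$ is ample, then $H^0(X,E_{k,m}T^*_X\otimes A^{-1})\ne0$ for all $m$ large enough. In particular we have the following upper bounds for $d(n,k)$, those of \cite{Div08} being in brackets:
$$
\begin{array}{|c||c|c|c|}
\hline
\mathbf n\backslash\mathbf k&3&4&5\\
\hline\hline
3&56\ (82)&32\ (74)&24\ (74)\\
\hline
4&-&126\ (329)&66\ (298)\\
\hline
5&-&-&240\ (1222)\\
\hline
\end{array}
$$
\end{thm}

The table also improves Merker's bounds $72$ for threefolds and $259$ for fourfolds \cite{Mer10}. For surfaces the direct computations of \cite{DEG00,Sun11} remain better.

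For the proof we deform the equations of the jet space, after adding some auxiliary variables, to linear equations whose cohomology is given by Bott's theorem. A correlation inequality then shows that $h^0$ exceeds $h^1$ on average. The comparison with $h^0-h^1$ is used for the graded bundle in \cite{Mer15,Cad24}, and the probabilistic reading of such counts goes back to \cite{Dem11}.

Together, the two theorems give the following.

\begin{cor}\label{main}
If $n\to\infty$ and $k-n=n^{1+o(1)}$, then
$$
d(n,k)\sim\frac{n\log n}{\phi(k/n)};\qquad\text{for instance,}\quad d(n,2n)\sim\frac{n\log n}{\log2-\frac12}.
$$
Moreover, there is an absolute constant $c>0$ such that
$$
c\,\frac{n\log k}{\phi(k/n)}\le d(n,k)\le\frac1c\,\frac{n\log k}{\phi(k/n)}\qquad\text{for all $n\ge2$ and all $k\ge n+n^{1-c}$.}
$$
\end{cor}

We expect that $d(n,k)\sim n\log k/\phi(k/n)$ as soon as $n$ and $k-n$ tend to infinity. Theorem \ref{ex} gives the upper bound in this generality, but we do not prove the lower bound throughout. For $k=n^\alpha$ with $\alpha>1$ fixed we obtain it only up to a constant factor, and for $k<n+n^{1-c}$ we do not obtain a matching lower bound.

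\section{Background Material and Preliminaries}

\subsection{Jet Differentials}

Let $J_kX\to X$ be the bundle of $k$-jets of germs $f\colon(\C,0)\to X$. Local sections of $E^{GG}_{k,m}T^*_X$ are the polynomials in $f',\dots,f^{(k)}$ of weighted degree $m$, where $f^{(j)}$ has weight $j$. Those of $E_{k,m}T^*_X$ are moreover invariant under the group $\mathbb G'_k$ of $k$-jets of reparametrizations tangent to the identity.

We shall work on the affine cone. Let $V=\C^{n+2}$, let $F\in S^dV^*$ define $X$, and write
$$
x(t)=x_0+x_1t+\dots+x_kt^k,\qquad F(x(t))=\sum_jF_j(x)\,t^j.
$$
For $1\le j\le k$, the polynomial $F_j$ is the sum of $dF_{x_0}(x_j)$ and of a polynomial in $x_0,\dots,x_{j-1}$. Therefore
$$
Y=\{x\in V^{k+1}\mid x_0\ne0,\ F_0(x)=\dots=F_k(x)=0\}
$$
is a tower of affine bundles over the punctured cone $\widehat X$, so it is smooth and irreducible. The \emph{degree} of a function on $Y$ will refer to homogeneity under $x\mapsto\lambda x$.

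\begin{lem}\label{cone}
The following are equivalent.
\begin{itemize}
\item[(a)] $H^0(X,E^{GG}_{k,m}T^*_X\otimes A^{-1})\ne0$ for some $m$ and some ample $A$.
\item[(b)] There is a non zero regular function of degree $-1$ on $Y$.
\item[(c)] $H^0(X,E_{k,m}T^*_X\otimes A^{-1})\ne0$ for every ample $A$ and all $m\ge m(A)$.
\end{itemize}
\end{lem}

\begin{proof}
In (a), taking a power of the section, we may assume $A=\OO_X(1)$, and this gives (b). Assume (b). The transformations $x(t)\mapsto v(t)\,x(\varphi(t))$, with $v$ a scalar series, $v(0)=1$ and $\varphi\in\mathbb G'_k$, form a unipotent group. It acts rationally on the functions of degree $-1$, so it has non zero invariants. These are permuted by $t\mapsto\lambda t$, hence there is one, say $P$, of pure weight $m_0$. The quotient of $Y$ by the multipliers $v(t)$ is $J_kX\times_X\widehat X$. Thus $P$ is a section of $E_{k,m_0}T^*_X(-1)$, and $m_0>0$. Let $\beta\ne0$ be a section of $T^*_X(2)$. If $m=rm_0+s$ with $0\le s<m_0$, then $P^r\beta^s$ is a section of $E_{k,m}T^*_X(2s-r)$. This gives (c), which clearly implies (a).
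\end{proof}

\subsection{Schur Powers}

Let $Q=\OO^{n+1}/\OO(-1)$ on $\PP^n$, and let $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$ be a partition, with Schur polynomial $s_\lambda$. For $b\in\mathbb Z$ put $y_i=\lambda_i-b+n+1-i$. By Bott's theorem \cite{Bott57}, the cohomology of $\Gamma^\lambda Q\otimes\OO(-b)$ has total dimension $s_\lambda(1^n)|y_1\cdots y_n|/n!$ and lies in the degree equal to the number of negative $y_i$. Hence
\begin{equation}\label{bott}
(h^0-h^1)\bigl(\Gamma^\lambda Q\otimes\OO(-b)\bigr)=\frac{s_\lambda(1^n)}{n!}\,\Phi(y),\qquad\Phi(y)=y_n\prod_{i<n}\max(y_i,0).
\end{equation}

\subsection{Probabilistic Tools}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm; distances between rectangular matrices refer to the latter. A standard Gaussian vector or matrix has independent complex Gaussian entries of mean $0$ and variance $1$. If $B$ is standard Gaussian and $\mathcal G$ is a measurable set, then \cite{Led01}
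\begin{equation}\label{conc}
\Prob\bigl(\dist(B,\mathcal G)\ge\tau\bigr)\le e^{-\tau^2/4}/\,\Prob(\mathcal G).
\end{equation}

The FKG inequality \cite{FKG71} states that, if a probability on a finite distributive lattice satisfies $\Prob(\lambda\vee\mu)\Prob(\lambda\wedge\mu)\ge\Prob(\lambda)\Prob(\mu)$, then $\EE(fg)\ge\EE f\,\EE g$ for all nondecreasing functions $f,g$.

Both proofs involve the random Hermitian matrix
\begin{equation}\label{W}
W=\sum_{j=1}^k\frac1j\,g_j^*g_j,
\end{equation}
where the $g_j$ are independent standard Gaussian row vectors.

\section{Proof of Theorem 1}

Fix $0<\eta\le1/100$ with $10\eta\le\epsilon$, and let $n\to\infty$, with $k$ and $d$ as in the statement. We write $a\lesssim b$ for $a\le n^{o(1)}b$, uniformly in all indices. Put
$$
\phi_0=\phi(k/n),\qquad p=\lfloor n^{1-\eta}\rfloor,\qquad n'=n+1-p.
$$
Then $\phi_0=n^{o(1)}$ and $\phi(k/n')\sim\phi_0$, while $k$ and $d$ are both $n^{1+o(1)}$. By semicontinuity and Lemma \ref{cone}, it suffices to find one smooth $X$ such that $Y$ has no non zero regular function of degree $-1$.

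\subsection{A Maximum Principle}

For a tuple $\zeta=(\zeta_0,\dots,\zeta_p)$ of vectors of a Hermitian space, let $\Gram(\zeta)$ be the matrix $(\langle\zeta_i,\zeta_{i'}\rangle)$.

\begin{dfn}
A complex vector space $T$ of such tuples is \emph{balanced} if the identity matrix $I$ lies in the closed convex cone generated by the $\Gram(\zeta)$, $\zeta\in T$.
\end{dfn}

Let $r_0=1$ and let $r_1,\dots,r_p>0$ be radii, to be chosen later. We regard $V^{p+1}$ as the subspace $x_{p+1}=\dots=x_k=0$ of $V^{k+1}$, and set
$$
Z=Y\cap V^{p+1},\qquad\Theta(x)=\Gram(x_0/r_0,\dots,x_p/r_p),\qquad K=\{x\in V^{p+1}\mid\Theta(x)=I\}.
$$
Thus $K$ is a compact manifold of real codimension $(p+1)^2$. For $x\in K$, let $x^\perp\simeq\C^{n'}$ be the orthogonal complement of $x_0,\dots,x_p$, and let
$$
T_x=\bigl\{\zeta\in(x^\perp)^{p+1}\bigm|(dF_j)_x(r_0\zeta_0,\dots,r_p\zeta_p)=0\text{ for }0\le j\le k\bigr\}.
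$$

\begin{prop}\label{max}
Suppose that $X$ is smooth and that
\begin{itemize}
\item[(i)] $0$ is a regular value of $(F_0,\dots,F_k)\colon K\to\C^{k+1}$;
\item[(ii)] the $k+1$ equations of $T_{x^*}$ are independent at some point $x^*\in Z\cap K$;
\item[(iii)] $T_x$ is balanced for every $x\in Z\cap K$.
\end{itemize}
Then every regular function of degree $-1$ on $Y$ is zero.
\end{prop}

\begin{proof}
By (i), $Z\cap K$ is contained in the open subset of $Z$ where the differentials of the $F_j$ are independent on $V^{p+1}$. Let $Z_0$ be the connected component of this open subset which contains $x^*$. It is invariant under scaling, and $Z_0\cap K$ is a compact manifold along which $\Theta|_{Z_0}$ is a submersion.

Along $Z_0$, the coordinates of $x_{p+1},\dots,x_k$ are part of a coordinate system on $Y$, and they cut out $Z_0$. So a function $P\ne0$ of degree $-1$ has a non zero leading form along $Z_0$, which is a homogeneous polynomial in these coordinates. Any of its non zero coefficients is a holomorphic function $f$ on $Z_0$ of degree $a<0$.

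By (ii), the complex tangent space to $Z_0\cap K$ at $x^*$ has complex codimension $(p+1)^2$ in the tangent space of $Z_0$. Hence $Z_0\cap K$ is a generic real submanifold of $Z_0$ near $x^*$, and $f$ does not vanish identically on it. Let $x\in Z_0\cap K$ be a point where $|f|$ is maximal. There is a Lagrange multiplier $\mathcal L$, a real linear form on Hermitian matrices, such that the function $\log|f|^2-\mathcal L\circ\Theta$ on $Z_0$ is critical at $x$. Its Hessian is nonpositive on the tangent space to $Z_0\cap K$.

For $\zeta\in T_x$, the whole complex line spanned by $(r_i\zeta_i)$ is tangent to $Z_0\cap K$. Since $\log|f|^2$ is pluriharmonic near $x$, the trace of the Hessian on this line gives $\mathcal L(\Gram(\zeta))\ge0$. By (iii), $\mathcal L(I)\ge0$. But the derivative in the radial direction gives $\mathcal L(I)=a<0$, a contradiction.
\end{proof}

We now write the equations of $T_x$ in normalised form. Let $G(t)=\sum_{i=0}^pr_i^2t^i$, and let $\mu_j$ and $\mu'_j$ be the coefficients of $t^j$ in $G^d$ and $G^{d-1}$. They are positive for $0\le j\le k$. The numbers $\alpha_{ij}=d\,r_i^2\mu'_{j-i}/\mu_j$ satisfy
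\begin{equation}\label{euler}
\sum_{i=0}^p\alpha_{ij}=d,\qquad\sum_{i=1}^pi\,\alpha_{ij}=j.
\end{equation}
Put $a_{ij}=\sqrt{\alpha_{ij}}$. For a matrix $B$ with $n'$ columns and with rows $g_0,\dots,g_k$, define
$$
(A^B\zeta)_j=\sum_{i=0}^{\min(p,j)}a_{ij}\,g_{j-i}\,\zeta_i,\qquad0\le j\le k.
$$
Given $x\in K$ and an orthonormal basis $(v_s)$ of $x^\perp$, define the matrix $B(F,x)=(B_{ls})$ by
\begin{equation}\label{B}
(\partial_{v_s}F)(x(t))=\sum_{l=0}^k\sqrt{d\mu'_l}\;B_{ls}\,t^l+O(t^{k+1}).
\end{equation}
Then $T_x=\ker A^{B(F,x)}$. When $F$ is random, $B(F,x)$ will be standard Gaussian, so we study this case first.

\subsection{Small Eigenvalues}

Let $B$ be standard Gaussian, and let $W$ be the matrix (\ref{W}), of size $n'$, built from its rows. The next lemma uses the resolvent method, as in \cite{SB95}.

\begin{lem}\label{edge}
There is an integer $u=n^{1-o(1)}$ such that, with probability at least $1/n$, the matrix $W$ has at least $u$ eigenvalues in $[0,(1+2\eta)\phi_0]$.
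\end{lem}

\begin{proof}
It suffices to show that the expected number of such eigenvalues is $n^{1-o(1)}$. Suppose that it is at most $n^{1-2\delta}$ along a subsequence, with $0<\delta<1/10$ fixed. Put $y=n^{-\delta}$, $z=(1+\eta)\phi_0+\ii y$ and
$$
s=\EE\tr(W-z)^{-1},\qquad s_j=g_j\bigl(W-g_j^*g_j/j-z\bigr)^{-1}g_j^*.
$$
The Sherman--Morrison formula gives
$$
n'+z\tr(W-z)^{-1}=\sum_{j=1}^k\frac{s_j}{j+s_j}.
$$
A Hermitian perturbation of rank one changes $\tr(W-z)^{-1}$ by at most $1/y$. By the Efron--Stein inequality, this trace therefore has variance $O(k/y^2)$. Given the other rows, $s_j$ has variance at most $n'/y^2$. Hence $\EE|s_j-s|^2=O(k/y^2)$. Since $zs_j$ and $zs$ have nonnegative imaginary parts, $|j+s_j|$ and $|j+s|$ are at least $jy/|z|$. Taking expectations, we get
\begin{equation}\label{self}
n'+zs=\sum_{j=1}^k\frac s{j+s}+O(n^{1/2+4\delta}).
\end{equation}

Let $\sigma$ be the expected sum of $(\rho-\operatorname{Re}z)^{-1}$ over the eigenvalues $\rho>(1+2\eta)\phi_0$. As $\EE\tr W=n'H_k$, on average at least half of the eigenvalues are at most $2H_k$, so $\sigma\gtrsim n$. Our assumption also gives $|s-\sigma|\lesssim n^{1-\delta}$. Dividing (\ref{self}) by $s$, we find
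$$
(1+\eta)\phi_0\le\sum_{j=1}^k\frac1{j+\sigma}-\frac{n'}\sigma+n^{-\delta+o(1)}\le\phi(k/n')+n^{-\delta+o(1)}=(1+o(1))\phi_0,
$$
which is absurd.
\end{proof}

Let $U\subset\C^{n'}$ be spanned by the eigenvectors of the $u$ smallest eigenvalues of $W$, and put $P_{ll'}=g_lg_{l'}^*/n'$. By the usual Gaussian tail bounds, outside an event of probability $o(1/n)$ we have
\begin{equation}\label{E1}
\|B\|\le3\sqrt k,\qquad|P_{ll'}-\delta_{ll'}|\le n^{-1/2}\log n\quad\text{for all }l,l'.
\end{equation}
On the intersection of (\ref{E1}) with the event of Lemma \ref{edge}, round each number $\|g_j|_U\|^2/u$ up to a positive multiple $\omega_j$ of $1/n$. There are at most $n^{2k}$ possible outcomes. So we may \emph{fix} positive numbers $\omega_1,\dots,\omega_k$ and an event $\mathcal E$, with $\Prob(\mathcal E)\ge\exp(-n^{1+o(1)})$, on which (\ref{E1}) holds and
\begin{equation}\label{E2}
\frac{\|g_j|_U\|^2}u\le\omega_j\quad(1\le j\le k),\qquad\sum_{j=1}^k\frac{\omega_j}j\le(1+3\eta)\phi_0.
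\end{equation}
Both $\mathcal E$ and $U$ are unchanged when the rows of $B$ are multiplied by scalars of modulus one. Finally, put
$$
j_0=\lfloor u/\log n\rfloor=n^{1-o(1)},\qquad J=\{j_0+1,\dots,k\}.
$$

\subsection{Choice of the Appropriate Radii}

The radii are chosen so that the equations of index $j\in J$ depend evenly on all the scales $n^\eta\le i\le n^{1-\eta}$. This is the origin of the factor $\log n$. Put $\theta_i=(i+n^\eta)^{-2}$.

\begin{lem}\label{radii}
There are $r_1,\dots,r_p>0$ such that, for $1\le i\le p$,
$$
\max_{j\in J}\alpha_{ij}\lesssim n\theta_i,\qquad\sum_{j\in J}\frac{i^2\alpha_{ij}}{j^2}\,\omega_j\le(1+8\eta)\frac{\phi_0}{\log n}.
$$
\end{lem}

\begin{proof}
For $j\in J$ put $c_j=\omega_j/j^2$, except that $c_k=\omega_k/k^2+\eta\phi_0/k$. Then $\eta\phi_0\le\sum jc_j\le(1+4\eta)\phi_0$, and both $c_k$ and $\sum c_j$ are $n^{-1+o(1)}$. Define $\gamma=n^{o(1)}$ by
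$$
\gamma\sum_{i=1}^pi\theta_i=(1+\eta)\sum_{j\in J}jc_j.
$$
Since $\sum i\theta_i\sim(1-2\eta)\log n$, we have $\gamma\le(1+7.5\,\eta)\phi_0/\log n$. The function
$$
(y_j)_{j\in J}\longmapsto\gamma\sum_{i=1}^p\theta_i\log\Bigl(\sum_{j\in J}c_j\exp(iy_j)\Bigr)-(1+\eta)\sum_{j\in J}jc_jy_j
$$
is unchanged when the same constant is added to all the $y_j$, and it tends to $+\infty$ with $\max y_j-\min y_j$. Let $(\log t_j)$ be a point where it is minimal, and put
$$
\nu_i=\frac{\gamma\theta_i}{\sum_jc_jt_j^i},\qquad r_i^2=\frac{\nu_i}d.
$$
The critical point equations read $\sum_ii\nu_it_j^i=(1+\eta)j$. So $t_j$ increases with $j$, and $\nu_it_j^i\le\gamma\theta_i/c_k\lesssim n\theta_i$. In particular $G(t)=1+o(1)$ for $0\le t\le t_k$. As $i^2\sum_jc_j\nu_it_j^i\le\gamma$, it only remains to prove that
\begin{equation}\label{llt}
\alpha_{ij}\le(1+o(1))\,\nu_it_j^i.
\end{equation}

Fix $j\in J$, and choose $t\in(0,t_j)$ with $d\,tG'(t)/G(t)=j$. Let $\Xi$ be a random integer with $\Prob(\Xi=i)=r_i^2t^i/G(t)$ for $0\le i\le p$, and let $S_d$ be the sum of $d$ independent copies of $\Xi$. Then $\EE S_d=j$ and
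$$
\alpha_{ij}=\frac{\nu_it^i}{G(t)}\cdot\frac{\Prob(S_{d-1}=j-i)}{\Prob(S_d=j)}.
$$
We estimate the last quotient by a local limit theorem.

Write $\nu_it^i=\theta_iq(i)$, where $q(x)=\gamma/\sum_{l\in J}c_l(t_l/t)^x$. This function is log-concave on $[0,\infty)$, with $q\lesssim n$ and $q(0)\gtrsim n$. Let $\ell$ be the largest number in $[0,p]$ such that $q(\ell)\ge q(0)/2$. By log-concavity,
$$
q(x)\gtrsim n\quad\text{on }[0,\ell],\qquad q(x)\lesssim n\,2^{-x/\ell}\quad\text{on }[0,p].
$$
From $j\le\sum i\theta_iq(i)\lesssim n^{1-2\eta}\ell^2$ we get $\ell\gtrsim n^\eta$. Hence $\Prob(\Xi=i)\gtrsim\ell^{-2}$ for $1\le i\le\ell$, while $\Prob(\Xi=0)\to1$. It follows that
$$
\sigma^2:=d\Var\Xi=n^{1+o(1)}\ell,\qquad\EE\,\Xi^3\lesssim\ell^2,
$$
and that the characteristic function $\chi$ of $\Xi$ satisfies, for $|\vartheta|\le\pi$,
$$
d\,(1-|\chi(\vartheta)|^2)\gtrsim\frac n{\ell^2}\sum_{1\le i\le\ell}(1-\cos i\vartheta)\gtrsim\min(n/\ell,\sigma^2\vartheta^2).
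$$
Since $n/\ell\ge n^\eta$, the function $|\chi|^{d-1}$ is smaller than any power of $1/n$ for $|\vartheta|\ge n^{\eta/10}/\sigma$. For $|\vartheta|\le n^{\eta/10}/\sigma$ we have $d|\vartheta|^3\EE\,\Xi^3\lesssim n^{-\eta/5}$, so that
$$
\chi(\vartheta)^d=\exp\bigl(\ii j\vartheta-\sigma^2\vartheta^2/2+o(1)\bigr).
$$
By Fourier inversion,
$$
\Prob(S_{d-1}=j-i)\le\frac1{2\pi}\int_{-\pi}^\pi|\chi|^{d-1}\sim\frac1{\sigma\sqrt{2\pi}}\sim\Prob(S_d=j),
$$
and (\ref{llt}) follows.
\end{proof}

We fix these radii, and put $b_{ij}=ia_{ij}/j$ for $1\le i\le p$ and $j\in J$. By (\ref{euler}), Lemma \ref{radii} and the hypothesis on $d$, we have $a_{0j}^2\le d$ and
\begin{equation}\label{ab}
a_{ij}^2\lesssim n\theta_i,\qquad b_{ij}^2\lesssim\frac1n,\qquad\sum_{i=1}^pa_{ij}b_{ij}=1,\qquad\frac dn\sum_{j\in J}b_{ij}^2\,\omega_j\le1-2\eta.
\end{equation}

\subsection{Construction of Tangent Vectors}

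Put $\tau=\sqrt{np}\,\log n$.

\begin{prop}\label{good}
There is a set $\mathcal G$ of matrices, of Gaussian measure at least $\exp(-n^{1+o(1)})$, such that $\ker A^{B'}$ is balanced whenever $\dist(B',\mathcal G)<3\tau$.
\end{prop}

\begin{proof}
We consider tuples $\zeta=Lz$ depending linearly on an auxiliary standard Gaussian vector $z$, and put
$$
M(\zeta)=\EE_z\Gram(\zeta),\qquad\|\zeta\|_*^2=\|M(\zeta)\|=\max_{|v|=1}\EE_z\Bigl|\sum_iv_i\zeta_i\Bigr|^2.
$$
This is a norm, and $\|M(\zeta)-M(\zeta')\|\le\|\zeta-\zeta'\|_*(\|\zeta\|_*+\|\zeta'\|_*)$. The block of $M(\zeta)$ with indices $1,\dots,p$ will be called its \emph{lower block}.

\smallskip
\emph{Step 1: an approximate solution.}
Let $B\in\mathcal E$, and let $A$ consist of the components of $A^B$ of index $j\in J$. For $w\in\C^J$ define a tuple $Rw$ by
$$
(Rw)_0=0,\qquad(Rw)_i=\frac1{n'}\sum_{j\in J}b_{ij}w_j\,g_{j-i}^*\quad(1\le i\le p).
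$$
Let $z$ be standard Gaussian in $U$, and set
$$
\zeta_0=z/\sqrt u,\qquad w=A(\zeta_0,0,\dots,0),\qquad\zeta=(\zeta_0,0,\dots,0)-Rw.
$$
The covariance matrix $C^0$ of $B\zeta_0$ has norm $\lesssim1$. So the covariance matrix $C$ of $w$ satisfies $\|C\|\lesssim n$, and $C_{jj}\le d\omega_j$ by (\ref{E2}). We claim that on a subset $\mathcal G\subset\mathcal E$ of at least half the measure we have, uniformly,
\begin{equation}\label{G}
\|AR-I\|_2^2\lesssim n^{1-\eta},\qquad\|M(\zeta)-\diag(1,\gamma_1,\dots,\gamma_p)\|=o(1),
\end{equation}
with $0\le\gamma_i\le1-2\eta$. To see this, fix $B\in\mathcal E$ and multiply its rows $g_l$ by independent uniform phases $\varepsilon_l$. By Markov's inequality, it suffices to prove (\ref{G}) in mean square over the phases.

First, $(AR)_{jj'}=\sum_{i\ge1}a_{ij}b_{ij'}P_{j-i,j'-i}$. For $j=j'$ this is $1+O(n^{-1/2}\log n)$. For $j\ne j'$ the terms are multiplied by distinct characters of the phases, so the mean square is $\lesssim\sum\theta_i/n\le n^{-1-\eta}$. This gives the first estimate.

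Next, for $i,i'\ge1$,
$$
M(\zeta)_{ii'}=\frac1{n'}\sum_{j,j'\in J}b_{ij}b_{i'j'}\,C_{jj'}\,P_{j'-i',j-i}.
$$
The term $(j,j')$ is multiplied by $\varepsilon_j\bar\varepsilon_{j-i}\bar\varepsilon_{j'}\varepsilon_{j'-i'}$. This character is trivial only if $(i,j)=(i',j')$. Hence the mean of the lower block is diagonal, with entries at most $1-2\eta+o(1)$ by (\ref{ab}). For given $i,i'$, a nontrivial character comes from at most two pairs $(j,j')$. So the sum of the variances of the entries of the lower block is
$$
\lesssim n^{-4}\sum_{j,j'}|C_{jj'}|^2\sum_{i,i'}|P_{j'-i',j-i}|^2\lesssim n^{-4}\cdot n^3\cdot(p+p^2/n)\lesssim n^{-\eta}.
$$
Finally $M(\zeta)_{00}=1$, and $M(\zeta)_{i0}=-\frac1{n'}\sum_jb_{ij}a_{0j}C^0_{j,j-i}$. Here the characters are $\varepsilon_j\bar\varepsilon_{j-i}$, and the sum over $i$ of the mean squares is $\lesssim n^{-2}\|C^0\|_2^2\lesssim1/n$. The claim is proved.

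\smallskip
\emph{Step 2: perturbation of the matrix.}
Let $B'=B+E$, with $B\in\mathcal G$ and $\|E\|_2^2<9\tau^2\lesssim n^{2-\eta}$. We keep $R$ and $\zeta$ as they were defined from $B$, and let $A'$ consist of the components of $A^{B'}$ of index $j\in J$. We have
$$
\|(A'-A)R\|_2\le\frac{\|EB^*\|_2}{n'}\sum_{i=1}^p\max_{j\in J}a_{ij}\,\max_{j\in J}b_{ij}\lesssim n^{(1-\eta)/2}.
$$
So $\Delta=A'R-I$ satisfies $\|\Delta\|_2^2\lesssim n^{1-\eta}$.

Call a tuple $\zeta'=Lz$ \emph{admissible} if $\EE_z|A'\zeta'|^2=\|A'L\|_2^2\lesssim n^{2-\eta}$. The tuple $\zeta$ of Step 1 is admissible. Indeed $A'\zeta=(A'-A)(\zeta_0,0,\dots,0)-\Delta w$, and these two terms have mean squares at most $d\|E\|_2^2/u$ and $\|\Delta\|_2^2\|C\|$. Any tuple $\zeta'=Lz$ with $\zeta'_0=0$ and $\|L\|^2\le2/u$ is admissible as well, since
$$
\|A'L\|_2^2\le\frac2u\,\|B'\|_2^2\sum_{i=1}^p\max_{j\in J}a_{ij}^2\lesssim n^{2-\eta}.
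$$

\smallskip
\emph{Step 3: exact solutions.}
We claim that for each admissible $Lz$ there are an orthogonal projection $\Pi$ of corank $o(u)$ and a tuple $\xi$, linear in $z$ and with values in $\ker A^{B'}$, such that $\|\xi-L\Pi z\|_*=o(1)$.

On a subspace $S\subset\C^J$ of codimension $\lesssim n^{1-\eta}$, the operator $\Delta$ has norm at most $1/2$. We impose on $z$ three sets of linear conditions.
\begin{itemize}
\item We restrict $z$ to a subspace of codimension at most $n^{1-\eta/2}$ on which $\|A'L\|^2\lesssim n^{1-\eta/2}$.
\item We ask that $A'Lz=(I+\Delta)w'$ for some $w'\in S$. This costs $\operatorname{codim}S$ conditions at most. The vector $w'$ is then linear in $z$, with $|w'|\le2|A'Lz|$, and $A'(Lz-Rw')=0$.
\item We ask that the $j_0+1$ remaining components of $A^{B'}(Lz-Rw')$ vanish.
\end{itemize}
Let $\Pi$ be the projection on the resulting subspace, and put $\xi=L\Pi z-Rw'(\Pi z)$. The covariance matrix of $w'(\Pi z)$ has norm $\lesssim n^{1-\eta/2}$. For a unit vector $v$, the squared Hilbert--Schmidt norm of $w\mapsto\sum v_i(Rw)_i$ is at most
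$$
\frac{\|B\|^2}{n'^2}\sum_{i,j}|v_i|^2b_{ij}^2\lesssim\frac1n.
$$
Thus $\|\xi-L\Pi z\|_*^2\lesssim n^{-\eta/2}$, as claimed.

\smallskip
\emph{Step 4: conclusion.}
Let $\mathcal C$ be the closed convex cone generated by the Gram matrices of the elements of $\ker A^{B'}$. In this step distances are taken in the operator norm. We apply Step 3 twice.

Let $M'$ be a Hermitian matrix of size $p$ with $0\le M'\le2I$. Then $0\oplus M'=M(Lz)$, where the component of index $0$ of $L$ vanishes and $\|L\|^2\le2/n'$. Replacing $z$ by $\Pi z$ changes this tuple by $o(1)$ in mean square. So $0\oplus M'$ is within $o(1)$ of $\mathcal C$.

Let $v\in\C^p$ with $|v|\le\eta/4$, and consider the admissible tuple $\zeta+(0,v_1\zeta_0,\dots,v_p\zeta_0)$. By (\ref{G}), its matrix has first column $(1,v)+o(1)$, and its lower block is at most $(1-\eta)I$. Replacing $z$ by $\Pi z$ can only decrease the lower block. It changes $\zeta_0$ by $o(1)$ in mean square, hence it changes the first column by $o(1)$. So $\mathcal C$ is within $o(1)$ of a matrix with first column $(1,v)$ and with lower block between $0$ and $(1-\eta)I$.

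Adding the two, we see that every Hermitian $M$ with $M_{00}=1$ and $\|M-I\|\le\eta/4$ is within $o(1)$ of $\mathcal C$. By scaling, the same holds, uniformly, for the whole ball of radius $\eta/10$ about $I$. No hyperplane can then separate $I$ from $\mathcal C$, and so $I\in\mathcal C$.
\end{proof}

\subsection{End of the Proof of Theorem 1}

Give $S^dV^*$ the unitarily invariant norm for which a standard Gaussian $F$ satisfies $\EE\,F(v)\overline{F(v')}=\langle v,v'\rangle^d$. For $x\in K$ we have $\langle x(t),x(t')\rangle=G(t\bar t')$. Therefore
$$
\begin{aligned}
\EE\,F(x(t))\,\overline{F(x(t'))}&=G(t\bar t')^d,\\
\EE\,\partial_{v_s}F(x(t))\,\overline{\partial_{v_{s'}}F(x(t'))}&=d\,\delta_{ss'}\,G(t\bar t')^{d-1},
\end{aligned}
$$
and the mixed covariances vanish. This means that the $F_j(x)/\sqrt{\mu_j}$ and the entries of the matrix $B(F,x)$ of (\ref{B}) form an orthonormal family of linear forms in $F$. In particular $B(F,x)$ is standard Gaussian, and it is $1$-Lipschitz in $F$.

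We need to control its dependence on $x$. Fix a point $x^*\in K$ and an orthonormal basis of its orthogonal complement. Each $h$ in the unitary group $\mathrm U(V)$ carries them to a point $hx^*$ and a basis for which $B(F,hx^*)=B(F\circ h,x^*)$. Let $N$ be the maximum of $\|B(F\circ h,x^*)\|_2$ over $h$. If $H$ is Hermitian with $\|H\|\le1$, then $s\mapsto B(F\circ h\exp(\ii sH),x^*)$ is an exponential sum with frequencies in $[-d,d]$. By Bernstein's inequality, $h\mapsto B(F\circ h,x^*)$ is therefore $dN$-Lipschitz for the length metric of the operator norm. So $N$ is at most twice the maximum over a $\frac1{2d}$-net of $\mathrm U(V)$. Such a net can be chosen with $\exp O(n^2\log n)$ points, whence $N\le n^2$ with probability tending to $1$.

The quotient $K=\mathrm U(V)/\mathrm U(n')$ has an $n^{-4}$-net with only $\exp O(np\log n)$ points. We apply (\ref{conc}) at each of them, recalling that $\tau^2=np\log^2n$. With probability tending to $1$ we get, in suitable bases,
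$$
\dist(B(F,x),\mathcal G)\le\tau+1\qquad\text{for all }x\in K.
$$
By Markov's inequality we can choose such an $F$ with $\sum_{j\le k}|F_j(x^*)|^2/\mu_j\le4k$. Moving it by at most $2\sqrt k=o(\tau)$, we arrange that $x^*\in Z$.

The map $A^B$ is onto for general $B$. Indeed, it is onto when the rows $g_0,g_{p+1},g_{2(p+1)},\dots$ are independent and the other rows are zero. So, after a further small perturbation of $F$ which keeps the $F_j(x^*)$ equal to zero, condition (ii) of Proposition \ref{max} holds. By the implicit function theorem it persists, with a nearby point, on a neighbourhood of $F$. We may assume that $\dist(B(\cdot,x),\mathcal G)<3\tau$ for all $x\in K$ on this neighbourhood, so that (iii) holds there by Proposition \ref{good}.

Finally, $(F,x)\mapsto(F_j(x))_{j\le k}$ is a submersion on $S^dV^*\times K$. By Sard's theorem, almost every polynomial in our neighbourhood satisfies (i) and defines a smooth hypersurface. Proposition \ref{max} applies to it, and Theorem \ref{van} is proved.\qed

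\section{Proof of Theorem 2}

In this section $n$, $k$ and $d$ are fixed.

\subsection{Random Partitions}

Let $q=e^{-\varepsilon}$ with $\varepsilon>0$. By Cauchy's identity,
$$
\Prob(\lambda)=s_\lambda(1^n)\,s_\lambda(q,q^2,\dots,q^k)\prod_{j=1}^k(1-q^j)^n
$$
is a probability on the partitions with at most $n$ parts. The size $|\lambda|$ has the law of a sum of $nk$ independent geometric variables, so each moment of $\varepsilon|\lambda|$ stays bounded as $\varepsilon\to0$. By Weyl's formulae, $\Prob(\lambda)$ is proportional to
$$
q^{\sum i\lambda_i}\prod_{i<j\le n}(\lambda_i-\lambda_j+j-i)\prod_{i<j\le k}(1-q^{\lambda_i-\lambda_j+j-i}),
$$
where $\lambda_j=0$ for $j>n$. Each factor either depends on one part only, or is a log-concave function of the difference of two parts. Hence the FKG condition holds on the lattice of partitions. By truncation, the FKG inequality applies to nondecreasing functions of polynomial growth.

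\begin{lem}\label{Lam}
We have $\lim_{\varepsilon\to0}\varepsilon\,\EE\lambda_n=\Lambda(n,k)>\phi\bigl(\frac{k+1}n\bigr)$.
\end{lem}

\begin{proof}
Laplace expansion in Weyl's formula gives
$$
s_\lambda(q,\dots,q^k)=\sum_{|I|=n}s_\lambda\bigl((q^i)_{i\in I}\bigr)\prod_{i\in I,\,j\notin I}(1-q^{j-i})^{-1}.
$$
We remove $r$ columns of length $n$ from $\lambda$ and use Cauchy's identity. This yields
$$
\Prob(\lambda_n\ge r)=\sum_{|I|=n}q^{r\sum_{i\in I}i}\prod_{i\in I,\,j\notin I}\frac{1-q^j}{1-q^{j-i}}.
$$
Summing over $r\ge1$, we obtain the limit.

For the inequality we use the known fact (cf.\ \cite{BP08}) that $\varepsilon\lambda$ converges in law to the spectrum $\rho_1\ge\dots\ge\rho_n$ of the matrix $W$ of (\ref{W}), now of size $n$. Let us recall why. For purely imaginary $x_1,\dots,x_n$,
$$
\EE\,\frac{s_\lambda(e^{\varepsilon x_1},\dots,e^{\varepsilon x_n})}{s_\lambda(1^n)}=\prod_{i,j}\frac{1-q^j}{1-q^je^{\varepsilon x_i}}\longrightarrow\prod_{i,j}\Bigl(1-\frac{x_i}j\Bigr)^{-1}=\EE\,e^{\sum x_iW_{ii}}.
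$$
By the Harish-Chandra--Itzykson--Zuber formula, the left hand side is, up to a factor tending to $1$, the characteristic function of a random unitary conjugate of $\varepsilon\diag(\lambda_i+n-i)$. L\'evy's theorem then gives the convergence. In particular $\Lambda(n,k)=\EE\rho_n$.

Given $\rho$, the entry $W_{11}$ has the law of $\sum\rho_i\pi_i$, with $\pi$ uniform on the standard simplex. For $s>0$ let $\psi_s(\rho)=\EE(e^{-sW_{11}}\mid\rho)$. This is a bounded nonincreasing continuous function of $\rho$, so FKG gives in the limit
$$
\EE(\rho_n\psi_s)\le\Lambda(n,k)\,\EE\psi_s.
$$
Up to a constant, $s^{n-1}e^{s\rho_n}\psi_s(\rho)$ is the integral of $\exp(-\sum_{i<n}(\rho_i-\rho_n)\pi_i)$ over $\{\pi_i\ge0,\ \sum_{i<n}\pi_i\le s\}$. It therefore increases with $s$, that is,
$$
\Bigl(\frac{n-1}s+\rho_n\Bigr)\psi_s+\partial_s\psi_s\ge0.
$$
Take expectations, using $\EE\psi_s=\prod_j(1+s/j)^{-1}$. We get
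$$
\Lambda(n,k)\ge\sum_{j=0}^k\frac1{j+s}-\frac ns>\log\Bigl(1+\frac{k+1}s\Bigr)-\frac ns,
$$
and it remains to maximise over $s$.
\end{proof}

\subsection{Deformation of the Jet Equations}

Let $\mathcal S=\bigoplus\mathcal S_m$ be the symmetric algebra of $\bigoplus_{j=1}^k\OO_X(-1)^{n+2}$, where the $j$-th summand has weight $j$. Its local sections are the functions of degree $0$ in $(x_0,\dots,x_k)$, with $x_0\in\widehat X$, which are polynomial in $x_1,\dots,x_k$. Thus $F_j$ is a section of $\mathcal S_j(d)$.

Choose $f_0,\dots,f_n\in H^0(X,\OO_X(d))$ without common zeros. They define a finite map $f\colon X\to\PP^n$ of degree $d^{n+1}$. Adjoin to $\mathcal S$ variables $w_{j,i}$, $1\le j\le k$, $0\le i\le n$, of weight $j$ and degree $0$. For $s\in\C$ put
$$
\mathcal B^s=\mathcal S[w]\Big/\Bigl(sF_j+(1-s)\sum_{i=0}^nf_i\,w_{j,i}\Bigr)_{1\le j\le k}.
$$

\begin{lem}\label{def}
If $(h^0-h^1)(X,\mathcal B^0_m(-1))>0$ for some $m$, then $Y$ has a non zero regular function of degree $-1$.
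\end{lem}

\begin{proof}
At every point of $X\times\C$, the $j$-th equation is a non zero linear form in the variables of weight $j$, plus a polynomial in the variables of lower weight. Locally, each equation thus eliminates one variable, and the $\mathcal B^s_m$ form a vector bundle on $X\times\C$.

Near $s=0$ the cohomology of $\mathcal B^s_m(-1)$ is computed by a complex of free modules, which we may take of ranks $h^i(\mathcal B^0_m(-1))$. By hypothesis the first differential has a kernel, so $h^0(\mathcal B^s_m(-1))>0$ for all $s$ near $0$. By semicontinuity this holds for all $s$. Now a section of $\mathcal B^1_m(-1)$ is a polynomial in the $w_{j,i}$ whose coefficients are regular functions of degree $-1$ on $Y$.
\end{proof}

At $s=0$ the two sets of variables separate, and $\mathcal B^0=\mathcal S\otimes f^*S^\bullet(Q^{\oplus k})$. By Cauchy's formula, $\mathcal B^0_m(-1)$ is a direct sum of bundles
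$$
f^*\Gamma^\lambda Q\otimes\OO_X(-N-1),
$$
where $N$ is the total degree in $x_1,\dots,x_k$.

The homogeneous coordinate ring of $X$ is free over $\C[f_0,\dots,f_n]$, with generators of degrees between $0$ and $(n+2)(d-1)$. So $f_*\OO_X(-N-1)$ is a direct sum of $d^{n+1}$ line bundles $\OO(-b)$, with
\begin{equation}\label{push}
\frac{N+1}d\le b\le\frac{N+1}d+n+2.
\end{equation}
By the projection formula, $h^0-h^1$ of each summand is therefore computed by (\ref{bott}).

\subsection{End of the Proof of Theorem 2}

Give mass $q^m$ to each of the above summands of $\mathcal B^0_m(-1)$, for all $m$, and normalise the total mass to $1$. Then $\lambda$ has the law considered above. The integer $N$ is \emph{independent} of $\lambda$, and it is a sum of independent geometric variables, $n+2$ for each ratio $q^j$. So $\varepsilon N$ has bounded moments, and $\varepsilon\,\EE N\to(n+2)H_k$.

Put $y_i=\varepsilon(\lambda_i-N/d)$. The function $\Phi$ is homogeneous of degree $n$ and locally Lipschitz. By (\ref{bott}) and (\ref{push}), the sum
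$$
\sum_mq^m\,(h^0-h^1)(X,\mathcal B^0_m(-1))
$$
is thus a positive multiple of $\EE\,\Phi(y)+O(\varepsilon)$. By Lemma \ref{Lam} and the hypothesis on $d$,
$$
\lim_{\varepsilon\to0}\EE y_n=\Lambda(n,k)-\frac{(n+2)H_k}d>0.
$$
By independence, the law of $(\lambda,-N)$ still satisfies the FKG condition, and each $y_i$ is a nondecreasing function of $(\lambda,-N)$. Applying the FKG inequality repeatedly, we obtain for $\varepsilon$ small
$$
\EE\,\Phi(y)\ge\EE y_n\prod_{i<n}\EE\max(y_i,0)\ge(\EE y_n)^n.
$$
Hence the sum is positive for $\varepsilon$ small, and one of its terms is positive. Lemmas \ref{def} and \ref{cone} give the required sections. The table is checked in the next section.\qed

\section{Final Calculations}

\subsection{The Table}

For $k=n$ the sum defining $\Lambda(n,k)$ has a single term. For $k=n+1$ it is the divided difference of $x^n/(S-x)$ at $1,\dots,n+1$, where $S=\binom{n+2}2$. Thus
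$$
\Lambda(n,n)=\frac2{n(n+1)},\qquad\Lambda(n,n+1)=\frac{S^n}{(S-1)(S-2)\cdots(S-n-1)}.
$$
The only other value needed is
$$
\Lambda(3,5)=\tfrac1{216}-\tfrac9{88}+\tfrac25-\tfrac{125}{324}+\tfrac9{10}-\tfrac{512}{81}+\tfrac{125}{16}+9-\tfrac{1125}{56}+\tfrac{250}{27}=0.47804\ldots
$$
For $(n,k)=(3,3),(3,4),(3,5),(4,4),(4,5),(5,5)$, the quotient $(n+2)H_k/\Lambda(n,k)$ is therefore
$$
55,\quad31.5,\quad23.88\ldots,\quad125,\quad65.01\ldots,\quad239.75.
$$

\subsection{Proof of Corollary 1}

Theorem \ref{ex} gives
$$
d(n,k)\le1+\frac{(n+2)H_k}{\phi(k/n)}\qquad\text{for all }k>n.
$$
This proves the upper bound in the second assertion. If $k-n=n^{1+o(1)}$, then $H_k\sim\log n$ and $\phi(k/n)=o(\log n)$, so the first assertion follows from Theorem \ref{van}.

For the remaining lower bound, note that $d(n,k)\ge n+3$. Indeed, for $d=n+2$ the hypersurface has a Ricci-flat K\"ahler metric by Yau's theorem. The graded pieces of $E^{GG}_{k,m}T^*_X$, which are tensor products of symmetric powers of $T^*_X$, are then semistable of slope $0$, and their negative twists have no sections.

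Suppose that no $c$ works. Then there is a sequence of pairs $(n,k)$, with $k>n$ and $k-n\ge n^{1-o(1)}$, along which $d(n,k)\phi(k/n)/(n\log k)\to0$. By the previous remark, $\phi(k/n)=o(\log k)$. This forces $n\to\infty$ and $\log k\sim\log n$. Hence $k-n=n^{1+o(1)}$, which contradicts the first assertion.\qed

\end{document}
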